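\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\IR}{\mathbb{R}}\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IC}{\mathbb{C}}\newcommand{\IT}{\mathbb{T}}
\newcommand{\CA}{\mathcal{A}}\newcommand{\CD}{\mathcal{D}}
\newcommand{\CF}{\mathcal{F}}\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}\newcommand{\CR}{\mathcal{R}}
\newcommand{\fp}{\mathfrak{p}}\newcommand{\fq}{\mathfrak{q}}
\newcommand{\id}{\operatorname{id}}\newcommand{\ad}{\operatorname{Ad}}
\newcommand{\prim}{\operatorname{Prim}}
\newcommand{\cc}{\simeq_{\mathrm{cc}}}
\newcommand{\cstar}{$\mathrm{C}^*$}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
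\newtheorem{defi}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}
\newtheorem{cori}[theoremi]{Corollary}

\title[Flows on Kirchberg algebras]{Flows on Kirchberg algebras: classification by the dual flow on primitive ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L55, 46L35}

\begin{document}

\begin{abstract}
We classify flows on Kirchberg algebras without assuming a Rokhlin-type property.
Let $\alpha$ be a flow on a separable, simple, nuclear \cstar-algebra $A$, and suppose that $\alpha$ is pointwise outer or that $A\rtimes_\alpha\IR$ is not simple.
We show that the dual flow has the Rokhlin property after tensoring with the trivial flow on $\CO_\infty$.
It follows that the cocycle conjugacy class of $\alpha\otimes\id_{\CO_2\otimes\CK}$ is determined by the dual flow on $\prim(A\rtimes_\alpha\IR)$.
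For $\alpha\otimes\id_{\CO_\infty\otimes\CK}$ one has to add the ideal-related $KK$-class of the crossed product.
As an application we answer a question of Szab\'o: for every $k\geq 2$ there is an $\IR^k$-action on a Kirchberg algebra that does not have the Rokhlin property, although its crossed product is a Kirchberg algebra and its restriction to every line is a Rokhlin flow.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\noindent
The classification of flows on \cstar-algebras up to cocycle conjugacy has been tied to the Rokhlin property ever since Kishimoto introduced it \cite{Ki96}.
Szab\'o \cite{Sz21} proved that every Kirchberg algebra carries a unique Rokhlin flow.
More generally, he proved that a Rokhlin flow on a separable, nuclear, $\CO_\infty$-absorbing \cstar-algebra is determined by its action on the primitive ideal space.
Uniqueness of Rokhlin actions of $\IR^k$ was obtained in \cite{Sz19} for strongly self-absorbing Kirchberg algebras, and by Gabe--Szab\'o \cite{GS} for all Kirchberg algebras.
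The classification theorems of \cite{GS} and of Pagliero--Szab\'o \cite{PS} apply to all second-countable locally compact groups.
For flows, however, their hypothesis of isometric shift-absorption is again the Rokhlin property.

This leaves out many flows.
A Rokhlin flow on a simple \cstar-algebra has a simple crossed product, which excludes for example every flow with a ground state.
For von Neumann algebras much more is known: building on work of Masuda--Tomatsu \cite{MT}, Houdayer and Marrakchi \cite{HM} have recently completed the classification of flows on the hyperfinite II$_1$ factor.

The aim of this paper is a corresponding theorem for Kirchberg algebras.
Call a flow $\alpha$ on a simple \cstar-algebra \emph{unobstructed} if every multiplier unitary that implements some $\alpha_t$ is fixed by $\alpha$.
This holds precisely when $\alpha$ is pointwise outer or its crossed product is not simple; see Lemma~\ref{lem:obstruction}.
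The following is our main result; see Theorem~\ref{thm:classification}.

\begin{theoremi}\label{A}
Let $\alpha$ and $\beta$ be unobstructed flows on separable, simple, nuclear \cstar-algebras $A$ and $B$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item The flows $\alpha\otimes\id_{\CO_2\otimes\CK}$ and $\beta\otimes\id_{\CO_2\otimes\CK}$ are cocycle conjugate if and only if there is a homeomorphism
\[
h:\prim(A\rtimes_\alpha\IR)\to\prim(B\rtimes_\beta\IR)
\]
that intertwines the dual flows.
\item The flows $\alpha\otimes\id_{\CO_\infty\otimes\CK}$ and $\beta\otimes\id_{\CO_\infty\otimes\CK}$ are cocycle conjugate if and only if there is such a homeomorphism over which the two crossed products are equivalent in ideal-related $KK$-theory.
\end{enumerate}
\end{theoremi}

In particular, part (ii) classifies all unobstructed, equivariantly $\CO_\infty$-stable flows on stable Kirchberg algebras.
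The dual flow on the primitive ideal space plays a role like that of the flow of weights.
Rokhlin flows correspond to the case in which this space is a point.
The general picture is much richer; see Corollaries~\ref{cor:O2} and~\ref{cor:range}.

\begin{cori}\label{B}
Unobstructed, equivariantly $\CO_2$-stable flows on $\CO_2$ are classified up to cocycle conjugacy by the dual flow on the primitive ideal space of the crossed product.
Every minimal flow on a second-countable, locally compact Hausdorff space occurs as a value of this invariant.
\end{cori}

By Takai duality and \cite{Sz21}, the statement of Theorem~\ref{A} holds for any two flows whose \emph{dual} flows have the Rokhlin property after the stabilization.
The duality between the Rokhlin property and invariant approximate innerness goes back to Kishimoto \cite{Ki03}.
What we prove is that this hypothesis on the dual flow is automatic.
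An equivalent formulation is the following Rokhlin-type theorem, in which $B$ need not be simple; see Theorem~\ref{thm:dual} and Corollary~\ref{cor:rokhlin}.

\begin{theoremi}\label{C}
Let $\beta$ be a flow on a separable, nuclear \cstar-algebra $B$ without non-trivial invariant ideals.
Then $\beta\otimes\id_{\CO_\infty}$ has the Rokhlin property if and only if $\beta$ is pointwise outer and $B\rtimes_\beta\IR$ is simple.
\end{theoremi}

The paper \cite{Sz19} ends by asking whether an $\IR^k$-action on a Kirchberg algebra has the Rokhlin property as soon as its restriction to every line does.
We use Theorem~\ref{A} to answer this in the negative; see Theorem~\ref{thm:multiflow}.
The example also shows that Theorems~\ref{A} and~\ref{C} do not extend to higher rank.

\begin{theoremi}\label{D}
For every $k\geq2$ there is an equivariantly $\CO_2$-stable action of $\IR^k$ on $\CO_2\otimes\CK$ without the Rokhlin property such that the restriction to every line is a Rokhlin flow and the crossed product is isomorphic to $\CO_2\otimes\CK$.
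\end{theoremi}

Let us describe the proof.
For a flow $\gamma$ on an arbitrary \cstar-algebra $E$, the crossed product $(A\otimes E)\rtimes\IR$ carries two commuting flows: the dual flow, and the flow induced by $\alpha\otimes\id_E$.
We show that the second one fixes every ideal.
Given an irreducible representation, let $N$ be the weak closure of $A$.
If $N\rtimes\IR$ has a non-trivial center, then its kernel is fixed at one non-zero time, and results about single automorphisms give all other times.
If $N\rtimes\IR$ is a factor, then we average the representation into a relative commutant.
The spectrum of this relative commutant is isotropic for a symmetric pairing on $\IR^2$, and this forces the kernel to be an induced ideal.
A convexity argument finally turns the statement about ideals into central sequences.

Several ingredients have known sources.
The averaging is that of Schwartz \cite{Sch}.
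The isotropy argument is modelled on the relative commutant theorem of Connes--Takesaki \cite{CT} and on the resonance phenomenon of Houdayer--Marrakchi \cite{HM}, and we claim no novelty for it.
The convexity argument follows a pattern familiar from \cite{ADH,OS}.

Two limitations should be stated clearly.
First, we do not classify the obstructed flows, that is, those that have a simple crossed product and are not pointwise outer.
Second, we do not remove the stabilization.
It does forget information, for instance KMS states.
Whether it is redundant for pointwise outer flows on Kirchberg algebras with purely infinite simple crossed product is a problem going back to Kishimoto, and we do not settle it; see Question~\ref{q}.

\section{Preliminaries}

\begin{nota}
We use the following conventions.
\begin{itemize}[leftmargin=*]
\item \cstar-algebras are separable unless they arise as multiplier algebras, sequence algebras or subalgebras of von Neumann algebras. Ideals are closed and two-sided.
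\item A flow is a point-norm continuous action of $\IR$. It is \emph{pointwise outer} if $\alpha_t$ is not implemented by a multiplier unitary for any $t\neq0$.
\item Cocycle conjugacy is denoted by $\cc$. Two actions are \emph{stably cocycle conjugate} if they are cocycle conjugate after tensoring with $\id_\CK$. An action $\alpha$ is \emph{equivariantly $\CD$-stable} if $\alpha\cc\alpha\otimes\id_\CD$.
\item The canonical unitaries of a crossed product are denoted by $\lambda_s$, and $\lambda(f)=\int f(s)\lambda_s\,ds$. The dual flow is given by $\hat\alpha_p(\lambda_s)=e^{ips}\lambda_s$.
\item For a closed subgroup $H\subseteq\IR$, an ideal of $A\rtimes_\alpha H$ is \emph{induced} if it equals $I\rtimes H$ for an $H$-invariant ideal $I\subseteq A$. This holds if and only if it is invariant under the dual action. The flow $\alpha$ extends to $A\rtimes_\alpha H$ by fixing each $\lambda_s$.
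\item A \emph{column} over $A$ is a finite tuple $x=(x_i)$ in $A$. We put $|x|^2=\sum_ix_i^*x_i$ and $\|x\|=\||x|^2\|^{1/2}$. Multiplication and automorphisms are applied entrywise.
\end{itemize}
\end{nota}

For an action $\alpha$ on $A$, let $F_{\infty,\alpha}(A)$ be the continuous part of Kirchberg's central sequence algebra $(A_\infty\cap A')/\operatorname{Ann}(A,A_\infty)$, as in \cite[Section 1]{Sz19}.
A bounded sequence of multipliers that asymptotically commutes with $A$ defines an element of this central sequence algebra.

\begin{defi}[see {\cite{Ki96} and \cite[Proposition 6.5]{Sz19}}]
An action $\alpha:\IR^k\curvearrowright A$ has the \emph{Rokhlin property} if for every $p\in\IR^k$ there is a unitary $u\in F_{\infty,\alpha}(A)$ with $\alpha_t(u)=e^{i\langle p,t\rangle}u$ for all $t\in\IR^k$.
\end{defi}

\begin{rem}\label{rem:rokhlin}
The Rokhlin property is invariant under stable cocycle conjugacy.
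It passes to restrictions to subspaces and to tensor products with arbitrary actions.
A Rokhlin action is pointwise outer, since inner automorphisms act trivially on the central sequence algebra.
Its dual action is pointwise approximately inner, so every ideal of its crossed product is induced.
\end{rem}

\begin{lemma}\label{lem:isometries}
Let $\beta$ be an equivariantly $\CO_\infty$-stable flow on $B$.
Suppose that for every $p\in\IR$ there is an isometry $y\in F_{\infty,\beta}(B)$ with $\beta_t(y)=e^{ipt}y$ for all $t$.
Then $\beta$ has the Rokhlin property.
\end{lemma}
\begin{proof}
Choose invariant isometries $r_1,r_2,\dots\in F_{\infty,\beta}(B)$ with orthogonal ranges.
Choose $y_1$ and $y_2$ as in the statement for $p=2\pi$ and $p=-2\pi\sqrt2$.
The isometries $r_1y_1,r_2y_2,r_3,r_4,\dots$ define a unital $*$-homomorphism $\CO_\infty\to F_{\infty,\beta}(B)$ that is equivariant for a quasi-free flow on $\CO_\infty$.
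This quasi-free flow has the Rokhlin property by \cite[Theorem 1.1]{BKR}; see also \cite[Example 6.8]{Sz19}.
The claim follows by the usual reindexing argument.
\end{proof}

\begin{defi}
Let $\alpha$ be a flow on a simple \cstar-algebra $A$.
If $\alpha_T=\ad(u)$ for a unitary $u\in\CM(A)$, then $u^*\alpha_s(u)$ is central for all $s$.
Hence there is $q\in\IR$ with $\alpha_s(u)=e^{iqs}u$ for all $s$.
We call $\alpha$ \emph{unobstructed} if $q=0$ for all such $T$ and $u$, and \emph{obstructed} otherwise.
\end{defi}

We rely on the following three theorems.

\begin{theorem}[Szab\'o \cite{Sz21}]\label{thm:szabo}
Let $D$ be a separable, nuclear, $\CO_\infty$-absorbing \cstar-algebra.
Two Rokhlin flows on $D$ that induce the same flow on $\prim(D)$ are cocycle conjugate.
\end{theorem}

\begin{theorem}[Kirchberg; see \cite{Ga20,Ga24}]\label{thm:kirchberg}
Let $D_1$ and $D_2$ be separable, nuclear, stable \cstar-algebras, and let $h:\prim(D_1)\to\prim(D_2)$ be a homeomorphism.
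If $D_1$ and $D_2$ absorb $\CO_2$, then $h$ is induced by an isomorphism.
If they absorb $\CO_\infty$, then $h$ is induced by an isomorphism if and only if $D_1$ and $D_2$ are equivalent in ideal-related $KK$-theory over $h$.
\end{theorem}

\begin{theorem}[Olesen--Pedersen \cite{OP}; see also \cite{KM}]\label{thm:OP}
Let $\vartheta$ be an automorphism of a separable \cstar-algebra $D$.
Every non-zero ideal of $D\rtimes_\vartheta\IZ$ intersects $D$ non-trivially if and only if, for every $m\neq0$, the set of fixed points of $\vartheta^m$ in the spectrum $\hat D$ has empty interior.
\end{theorem}

Applying this to all invariant quotients, we see that every ideal of $D\rtimes_\vartheta\IZ$ is induced if and only if no power $\vartheta^m$, $m\neq 0$, fixes a non-empty relatively open subset of a closed $\vartheta$-invariant subset of $\hat D$ pointwise.

\section{Ideals of crossed products with coefficients}

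\begin{nota}\label{nota:coefficients}
Let $\alpha$ be a flow on a nuclear \cstar-algebra $A$, and let $\gamma$ be a flow on an arbitrary \cstar-algebra $E$.
We write
\[
\CA=(A\otimes E)\rtimes_{\alpha\otimes\gamma}\IR .
\]
Let $\tau$ be the dual flow on $\CA$.
Let $\sigma$ be the flow that acts as $\alpha\otimes\id_E$ on $A\otimes E$ and fixes each $\lambda_s$.
Then $(t,p)\mapsto\sigma_t\tau_p$ is an action of $\IR^2$.
\end{nota}

\begin{rem}\label{rem:green}
Let $\delta$ be a flow on $D$, and let $p,T>0$ satisfy $pT=2\pi$.
Exchanging the order of the two crossed products gives
\[
(D\rtimes_\delta\IR)\rtimes_{\hat\delta}p\IZ\cong\big(D\otimes C(\IR/T\IZ)\big)\rtimes\IR .
\]
By Green's imprimitivity theorem \cite{Gr}, the ideals of this algebra correspond bijectively to those of $D\rtimes_\delta T\IZ$.
Under this bijection:
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item the extension of $\hat\delta$ corresponds to the dual action on $D\rtimes_\delta T\IZ$;
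\item the induced ideals of $(D\rtimes_\delta\IR)\rtimes p\IZ$ correspond to the $\delta$-invariant ideals of $D\rtimes_\delta T\IZ$.
\end{enumerate}
For (b), note that the dual circle action is given by translations of $\IR/T\IZ$.
Up to the inner automorphisms $\ad(\lambda_s)$, these agree with the automorphisms $\delta_{-s}\otimes\id$.
\end{rem}

\begin{lemma}\label{lem:discrete}
In the setting of Notation~\ref{nota:coefficients}, suppose that every ideal of $A\rtimes_\alpha T\IZ$ is induced, for every $T>0$.
Then an ideal of $\CA$ is $\tau$-invariant as soon as it is invariant under $\tau_p$ for one $p\neq0$.
\end{lemma}
\begin{proof}
We first show that every ideal of $(A\otimes E)\rtimes T\IZ$ is induced.
Suppose not.
By Theorem~\ref{thm:OP} there are $m\geq1$, a closed subset $F$ of the spectrum of $A\otimes E$, and a non-empty relatively open set $V\subseteq F$ that is fixed pointwise by $(\alpha\otimes\gamma)_{mT}$.

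Pick a point of $V$.
As $A$ is nuclear, its kernel has the form $\fp\otimes E+A\otimes\fq$ for primitive ideals $\fp\subset A$ and $\fq\subset E$.
Let $\rho$ be an irreducible representation of $E$ with kernel $\fq$.
The map $\pi\mapsto\pi\otimes\rho$ from the spectrum of $A/\fp$ to $F$ is continuous.
The preimage $V'$ of $V$ is therefore open, and it contains every faithful irreducible representation of $A/\fp$.
For $\pi\in V'$, the representations $(\pi\circ\alpha_{mT})\otimes(\rho\circ\gamma_{mT})$ and $\pi\otimes\rho$ are equivalent.
Hence so are $\pi\circ\alpha_{mT}$ and $\pi$.
Thus $\alpha_{mT}(\fp)=\fp$, and $\alpha_{mT}$ fixes a non-empty open subset of the spectrum of $A/\fp$ pointwise.
By Theorem~\ref{thm:OP}, this contradicts the hypothesis for $mT$.

Now let $J\subseteq\CA$ be a $\tau_p$-invariant ideal with $p>0$, and put $T=2\pi/p$.
By what we have shown and Remark~\ref{rem:green}(a), the ideal $J\rtimes p\IZ$ of $\CA\rtimes_\tau p\IZ$ is invariant under the extension of $\tau$.
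Hence $J$ is $\tau$-invariant.
\end{proof}

We also need a version for subgroups of $\IR^2$ that may meet neither coordinate axis.

\begin{lemma}\label{lem:cocompact}
Keep the hypothesis of Lemma~\ref{lem:discrete}, and let $L\subseteq\IR^2$ be a closed, cocompact subgroup.
Then every $L$-invariant ideal of $\CA$ is $\tau$-invariant.
\end{lemma}
\begin{proof}
We write $gJ$ for the image of an ideal $J$ under $g\in\IR^2$.
Every proper $L$-invariant ideal is an intersection of ideals of the form $J=\bigcap_{l\in L}lP$ with $P$ primitive.
So it suffices to treat such an ideal $J$.
It has the following property: if $J$ contains a finite intersection of $L$-invariant ideals, then it contains one of them.

The stabilizer of $J$ is closed and contains $L$.
Let $K$ be the quotient of $\IR^2$ by this stabilizer; it is a compact group.
The set $\{k\in K: kJ\subseteq J\}$ is a closed subsemigroup of $K$, hence a subgroup.
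It is therefore equal to $\{0\}$.
We claim that
\begin{equation}\label{eq:separation}
\bigcap_{k\in F}kJ\not\subseteq J\qquad\text{for every compact set } F\subseteq K\setminus\{0\}.
\end{equation}
For $k\in F$, choose a positive element $b_k\in kJ$ whose image in $\CA/J$ has norm greater than $1$.
The smallest $L$-invariant ideal $I_k$ containing $(b_k-1)_+$ is not contained in $J$.
If $k'$ is close to $k$, then $b_k$ has distance less than $1$ from $k'J$ by continuity of the action.
Thus $(b_k-1)_+\in k'J$, and so $I_k\subseteq k'J$.
By compactness, a finite intersection of the ideals $I_k$ is contained in $\bigcap_{k\in F}kJ$.
This finite intersection is not contained in $J$, which proves \eqref{eq:separation}.

Suppose that $J$ is not $\tau$-invariant.
Then there are a character $\chi$ of $K$ and $T\neq0$ with $\chi(0,p)=e^{ipT}$ for all $p$.
The ideal $J_0=\bigcap_{k\in\ker\chi}kJ$ is invariant under $\tau_{2\pi/T}$, and hence under $\tau$ by Lemma~\ref{lem:discrete}.
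For $F=\chi^{-1}(-1)$ we obtain
\[
\bigcap_{k\in F}kJ=\tau_{\pi/T}(J_0)=J_0\subseteq J,
\]
contradicting \eqref{eq:separation}.
\end{proof}

\begin{lemma}\label{lem:obstruction}
Let $\alpha$ be a flow on a simple \cstar-algebra $A$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $\alpha$ is unobstructed, then every ideal of $A\rtimes_\alpha T\IZ$ is $\alpha$-invariant, for every $T>0$.
\item If $\alpha$ is obstructed, then $\hat\alpha_q$ is inner for some $q\neq0$.
\item The flow $\alpha$ is obstructed if and only if $A\rtimes_\alpha\IR$ is simple and $\alpha$ is not pointwise outer.
\end{enumerate}
\end{lemma}
\begin{proof}
We first describe $\prim(A\rtimes T\IZ)$.
If all non-zero powers of $\alpha_T$ are outer, then $A\rtimes T\IZ$ is simple by \cite{Ki81}.
Otherwise let $m\geq1$ be minimal such that $\alpha_{mT}=\ad(u)$ is inner.
Write $\alpha_s(u)=e^{iqs}u$.
Choose $j\geq1$ minimal with $e^{ijqT}=1$; it exists because $\alpha_{mT}(u)=u$.
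Then $z=(u^*\lambda_{mT})^j$ is a central multiplier of $A\rtimes T\IZ$, and $\alpha_s(z)=e^{-ijqs}z$.
The subalgebra $A\rtimes mT\IZ\cong A\otimes C(\IT)$ has primitive ideal space $\IT$.
The automorphism $\ad(\lambda_T)$ rotates this circle with order $j$, and the quotient circle is the spectrum of $z$.
The fibres of $A\rtimes T\IZ$ over the spectrum of $z$ are thus Morita equivalent to twisted crossed products of $A$ by outer actions of $\IZ/(m/j)\IZ$.
These are simple by \cite{Ki81} and the stabilization trick.
So $\prim(A\rtimes T\IZ)$ is a circle, on which $\alpha$ acts trivially if $q=0$ and transitively if $q\neq0$.
This proves (i).

Now suppose that $\alpha_T=\ad(u)$ with $T>0$ and $\alpha_s(u)=e^{iqs}u$.
The multiplier $u^*\lambda_T$ of $A\rtimes_\alpha\IR$ implements $\hat\alpha_q$, which proves (ii).
If $q=0$, then this multiplier is central and not scalar, so $A\rtimes_\alpha\IR$ is not simple.

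If $q\neq0$, put $T'=2\pi/|q|$.
Then $T\in T'\IZ$.
Up to a scalar, $u$ is a power of a unitary implementing the first inner power of $\alpha_{T'}$, so that unitary is not invariant either.
By the first paragraph, $A\rtimes T'\IZ$ has no non-trivial $\alpha$-invariant ideals.
By Remark~\ref{rem:green}(b), $A\rtimes_\alpha\IR$ has no non-trivial $\hat\alpha_q$-invariant ideals.
As $\hat\alpha_q$ is inner, $A\rtimes_\alpha\IR$ is simple.
This proves (iii).
\end{proof}

By (iii), being unobstructed is invariant under stable cocycle conjugacy and under tensoring with $\id_{\CO_\infty}$ or $\id_{\CO_2}$.

\begin{cor}\label{cor:sigma}
In the setting of Notation~\ref{nota:coefficients}, suppose that $A$ is simple and $\alpha$ is unobstructed.
Then an ideal of $\CA$ is $\sigma$-invariant as soon as it is invariant under $\sigma_t$ for one $t\neq0$.
\end{cor}
\begin{proof}
Put $C=A\rtimes_\alpha\IR$.
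By Lemma~\ref{lem:obstruction}(i) and Remark~\ref{rem:green}(b), every ideal of $C\rtimes_{\hat\alpha}p\IZ$ is induced, for every $p>0$.
So Lemma~\ref{lem:discrete} applies to the flow $\hat\alpha$ on the nuclear \cstar-algebra $C$.

Let $\mu_t$ denote the canonical unitaries of $\CA\rtimes_\sigma\IR$.
The unitary groups $\mu_s$ and $\lambda_s\mu_s^*$ implement $\alpha_s\otimes\id$ and $\id\otimes\gamma_s$, respectively.
They give an isomorphism
\[
\CA\rtimes_\sigma\IR\cong C\otimes(E\rtimes_\gamma\IR),\qquad \hat\sigma_p=\hat\alpha_p\otimes\hat\gamma_{-p}.
\]
By Takai duality, the ideals of $\CA$ correspond to those of $\big(C\otimes(E\rtimes_\gamma\IR)\big)\rtimes_{\hat\sigma}\IR$, and $\sigma$ corresponds to the dual flow.
Now apply Lemma~\ref{lem:discrete}.
\end{proof}

\section{Relative commutants of flows}

\begin{nota}\label{nota:vN}
Let $N$ be a von Neumann algebra on a separable Hilbert space $\CH$.
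Let $(U_s)_{s\in\IR}$ be a strongly continuous unitary group normalizing $N$, and put $\alpha_s=\ad(U_s)|_N$.
On $L^2(\IR,\CH)=\CH\otimes L^2(\IR)$ define, for $s,p\in\IR$ and $b\in N$,
\[
(\Lambda_s\xi)(r)=\xi(r-s),\qquad (v_p\xi)(r)=e^{-ipr}\xi(r),\qquad (\iota(b)\xi)(r)=\alpha_r(b)\xi(r),
\]
and put $\tilde U_s=(U_s\otimes1)\Lambda_s$.
On $\tilde N=N\bar\otimes B(L^2(\IR))$ we have the commuting flows $\tilde\alpha_s=\ad(\tilde U_s)$ and $\theta_p=\ad(v_p)$, and
\begin{equation}\label{eq:weyl}
\tilde\alpha_s(v_p)=e^{ips}v_p,\qquad \theta_p(\Lambda_s)=e^{-ips}\Lambda_s,\qquad \Lambda_s\iota(b)\Lambda_s^*=\iota(\alpha_{-s}(b)).
\end{equation}
Let $M=\tilde N^{\tilde\alpha}$.
By Takesaki duality \cite[Chapter X]{Ta}, $M$ is generated by $\iota(N)$ and the $\Lambda_s$, so it is a copy of $N\rtimes_\alpha\IR$.
Moreover, the elements $mv_p$ with $m\in M$ and $p\in\IR$ span a weak-$*$ dense subspace of $\tilde N$.
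Finally, let
\[
\CR=M'\cap\tilde N,\qquad \kappa_{(t,p)}=(\tilde\alpha_t\circ\theta_p)|_\CR .
\]
Then $\kappa$ is an action of $\IR^2$ on $\CR$.
\end{nota}

\begin{lemma}\label{lem:resonance}
Suppose that $M$ is a factor.
Then the kernel $L$ of $\kappa$ is cocompact in $\IR^2$ or contains $\{0\}\times\IR$.
\end{lemma}
\begin{proof}
We write $\hat f(q)=\int f(t)e^{iqt}\,dt$.
Let $S\subseteq\IR^2$ be the Arveson spectrum of $\kappa$, where $(q,s)$ denotes the character $(t,p)\mapsto e^{i(qt+sp)}$.
Since $\CR^{\tilde\alpha}$ is the center of $M$, the flow $\tilde\alpha$ is ergodic on $\CR$.
Hence so is $\kappa$.

\textbf{Step 1: A commutation formula.}
Let $f$ be a Schwartz function.
Let $F$ be the Schwartz function on $\IR^2$ with $\int F(p,t)e^{iqt}\,dt=\hat f(q)f(p-q)$.
We claim that for $x\in\CR$ and $y\in\tilde N$,
\begin{equation}\label{eq:commutation}
\Big(\int f(t)\tilde\alpha_t(y)\,dt\Big)\Big(\int f(p)\theta_p(x)\,dp\Big)=\iint F(p,t)\,\theta_p(x)\,\tilde\alpha_t(y)\,dp\,dt .
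\end{equation}
Both sides are normal in $y$, so we may assume that $y=mv_q$ with $m\in M$.
Then $\tilde\alpha_t(y)=e^{iqt}y$, and $yx'=\theta_q(x')y$ for all $x'\in\CR$.
So both sides equal $\hat f(q)\int f(p-q)\theta_p(x)\,dp\cdot y$.
Note also that
\[
\iint F(p,t)e^{i(sp+qt)}\,dp\,dt=\hat f(q)\hat f(s)e^{iqs}.
\]

\textbf{Step 2: Isotropy.}
We claim that
\begin{equation}\label{eq:isotropy}
q's+qs'\in2\pi\IZ\qquad\text{for all }(q,s),(q',s')\in S .
\end{equation}
Suppose that this fails for some pair.
Choose compact neighbourhoods $\Omega$ of $(q,s)$ and $\Omega'$ of $(q',s')$ such that it fails on all of $\Omega\times\Omega'$.
Choose non-zero elements $x,y\in\CR$ with spectra in $\Omega$ and $\Omega'$, respectively.
Take $f$ with $\hat f=1$ on an interval whose interior contains all coordinates of points of $\Omega\cup\Omega'$.
Then the left-hand side of \eqref{eq:commutation} is $yx$.

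We may apply \eqref{eq:commutation} again to each product on its right-hand side, with the roles of the two factors exchanged.
This gives
\[
yx=\int_{\IR^4}F(p,t)F(p',t')\,\kappa_{(t,p')}(y)\,\kappa_{(t',p)}(x)\,dp\,dt\,dp'\,dt' .
\]
The same identity holds for all translates of $x$ and $y$.
The bounded function $\Phi(g,h)=\kappa_g(y)\kappa_h(x)$ on $\IR^2\times\IR^2$ has spectrum in $\Omega'\times\Omega$.
The identity says that $\Phi$ is fixed by convolution with an integrable function whose Fourier transform on $\Omega'\times\Omega$ is $e^{i(q's+qs')}$.
This never takes the value $1$, so $\Phi=0$ by Wiener's theorem.

Thus the range of $x$ lies in the common kernel of the operators $\kappa_g(y)$.
The projection onto this kernel belongs to $\CR$, is $\kappa$-invariant, and is different from $1$.
By ergodicity it is zero, and so $x=0$.
This contradiction proves \eqref{eq:isotropy}.

\textbf{Step 3: Conclusion.}
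Let $\bar S$ be the closed subgroup generated by $S$.
Then \eqref{eq:isotropy} holds on $\bar S$, and $L$ is the annihilator of $\bar S$.
If $\bar S$ is discrete, then $L$ is cocompact.
Otherwise $\bar S$ contains a line $\IR(q_0,s_0)$.
Then \eqref{eq:isotropy} forces $q_0s+qs_0=0$ for all $(q,s)\in\bar S$.
In particular $q_0s_0=0$, and $\bar S$ is a coordinate axis.
If $\bar S=\IR\times\{0\}$, then $L=\{0\}\times\IR$.
The case $\bar S=\{0\}\times\IR$ cannot occur, since then the ergodic flow $\tilde\alpha|_\CR$ would be trivial, giving $\CR=\IC$.
\end{proof}

The next lemma is classical.

\begin{lemma}\label{lem:eigen}
Let $\theta$ be an ergodic flow on an abelian von Neumann algebra $Z\neq\IC$ with separable predual.
Then there are $t\neq0$ and unitaries $z_n\in Z$ such that $\|\theta_p(z_n)-e^{ipt}z_n\|\to0$, uniformly for $p$ in compact sets.
\end{lemma}
\begin{proof}
If $\theta$ is periodic or is the translation flow on $\IR$, then it has exact eigenfunctions.
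Otherwise, by the Ambrose--Kakutani representation of non-singular flows \cite[Chapter XII]{Ta}, it is a flow built under a ceiling function $c$.
Passing to a smaller base, we may assume that $c\geq n$.
Over each point of the base choose $j\in\IZ$ measurably with $|2\pi j/c-1|\leq2\pi/n$.
Let $z_n$ take the value $e^{2\pi ijr/c}$ at height $r$.
Along every orbit, $z_n$ is continuous and its phase has speed within $2\pi/n$ of $1$.
So the claim holds with $t=1$ or $t=-1$, depending on the orientation.
\end{proof}

\section{The Rokhlin property for dual flows}

The following proposition is the heart of the paper.

\begin{prop}\label{prop:ideals}
Let $\alpha$ be an unobstructed flow on a simple, unital, nuclear \cstar-algebra $A$.
Let $\gamma$ be a flow on any \cstar-algebra $E$.
Then every ideal of $\CA=(A\otimes E)\rtimes_{\alpha\otimes\gamma}\IR$ is $\sigma$-invariant.
\end{prop}
\begin{proof}
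It suffices to consider the kernel $Q$ of an irreducible representation $\Pi$ of $\CA$ on a Hilbert space $\CH$.
It is given by commuting representations $\pi$ of $A$ and $\rho$ of $E$ together with a unitary group $U$.
Put $N=\pi(A)''$ and use Notation~\ref{nota:vN}.
Every element of $M$ commutes with $\rho(E)\otimes1$ and with $\tilde U$.

An $\alpha$-invariant central element of $N$ commutes with $\Pi(\CA)$ and is thus a scalar.
A $\theta$-invariant central element of $M$ is central in $\tilde N$ and $\tilde\alpha$-invariant, so it is a scalar as well.
Hence $\theta$ is ergodic on the center of $M$.

\textbf{Case 1: $M$ is not a factor.}
Choose $t\neq0$ and central unitaries $z_n\in M$ as in Lemma~\ref{lem:eigen}, and put $y_n=z_n\Lambda_t$.
By \eqref{eq:weyl}, we have $\|[y_n,v_p]\|\to0$ uniformly on compact sets.
Hence $\|[y_n,g]\|\to0$ for every $g\in C_0(\IR)$, acting by multiplication.
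The unitary $y_n$ commutes with $\rho(E)\otimes1$, with $\tilde U_s$ and with $\Lambda_s$, and therefore also with $U_s\otimes1$.
Moreover $y_n\iota(b)y_n^*=\iota(\alpha_{-t}(b))$ for $b\in N$.

Consider a finite sum $Y=\sum_j(a_j\otimes e_j)\lambda(f_j)\in\CA$.
For $r\in\IR$, put
\[
Y_r=\sum_j\iota\big(\pi(\alpha_r(a_j))\big)\big(\rho(e_j)U(f_j)\otimes1\big).
\]
Then $y_nY_0y_n^*=Y_{-t}$.
Given $\varepsilon>0$, choose $g\in C_c(\IR)$ of norm one with support so close to $0$ that
\[
\big\|gY_r-g\big(\Pi(\sigma_r(Y))\otimes1\big)\big\|\leq\varepsilon\qquad\text{for } r=0,-t .
\]
Thus $\|gY_r\|$ is within $\varepsilon$ of $\|\Pi(\sigma_r(Y))\|$.
On the other hand, $\|gY_{-t}\|=\|y_n^*gy_nY_0\|\to\|gY_0\|$.
It follows that $\|\Pi(\sigma_{-t}(Y))\|=\|\Pi(Y)\|$.
Such elements $Y$ are dense, so $Q$ is $\sigma_t$-invariant.
By Corollary~\ref{cor:sigma}, it is $\sigma$-invariant.

\textbf{Case 2: $M$ is a factor.}
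Then $\alpha$ is pointwise outer.
Indeed, if $\alpha_T=\ad(u)$ with $T\neq0$, then $u$ is invariant, and $\iota(\pi(u))\Lambda_T$ is a non-scalar central element of $M$.
So $A\rtimes_\alpha T\IZ$ is simple for all $T>0$ by \cite{Ki81}, and Lemmas~\ref{lem:discrete} and~\ref{lem:cocompact} apply.

Let $\tilde\Pi$ be the representation of $\CA$ given by $\pi\otimes1$, $\rho\otimes1$ and $\tilde U$.
Let $P_n\in M$ be the spectral projection of the unitary group $\Lambda$ for the interval $[-1/n,1/n]$.
Since $\|(\Lambda_s-1)P_n\|\leq|s|/n$, we have
\begin{equation}\label{eq:lowenergy}
\big\|\big(\tilde\Pi(Y)-\Pi(Y)\otimes1\big)P_n\big\|\to0\qquad\text{for all }Y\in\CA .
\end{equation}
As $M$ is a factor and $P_n\neq0$, there are elements $V_{n,i}\in P_nM$, $i\geq1$, with $\sum_iV_{n,i}^*V_{n,i}=1$ strongly.
As $A$ is nuclear, $N$ and $M$ are injective.
So $M$ is generated by an increasing sequence of finite-dimensional unital subalgebras $M_n$; see \cite{Co} and \cite[Chapter XVI]{Ta}.
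Define unital completely positive maps on $B(L^2(\IR,\CH))$ by
\[
\Theta_n(x)=\int_{\mathcal U(M_n)}\sum_iu^*V_{n,i}^*\,x\,V_{n,i}u\;du .
\]
Let $\Theta$ be a point-weak-$*$ limit of the $\Theta_n$ along a free ultrafilter.
Put
\[
\Psi(a)=\Theta(\pi(a)\otimes1),\qquad\hat\Psi(Y)=\Theta(\tilde\Pi(Y)),\qquad a\in A,\ Y\in\CA .
\]
These maps have the following properties.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item We have $\Psi(A)\subseteq\CR$, since $\Theta_n$ maps $\tilde N$ into $M_n'\cap\tilde N$.
\item We have $\Psi\circ\alpha_t=\tilde\alpha_t\circ\Psi$, and
\[
\hat\Psi\big((a\otimes e)\lambda(f)\big)=\Psi(a)\,(\rho(e)\otimes1)\,\tilde U(f).
\]
This holds because $M$ commutes with $\rho(E)\otimes1$ and $\tilde U$.
\item We have $\hat\Psi(Q)=0$, by \eqref{eq:lowenergy}.
\end{enumerate}
Let $Q'$ be the largest ideal of $\CA$ on which $\hat\Psi$ vanishes.
By (c), we have $Q\subseteq Q'$.

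Let $(t,p)$ belong to the kernel $L$ of $\kappa$.
By (a) and (b), we have $\Psi(\alpha_t(a))=v_p^*\Psi(a)v_p$.
By \eqref{eq:weyl}, we have $e^{ips}v_p\tilde U_s=\tilde U_sv_p$.
Together with (b) this gives
\[
\hat\Psi(\sigma_t\tau_p(Y))=v_p^*\hat\Psi(Y)v_p,\qquad Y\in\CA .
\]
Hence $Q'$ is $L$-invariant.
By Lemmas~\ref{lem:resonance} and~\ref{lem:cocompact}, it is $\tau$-invariant, and therefore induced.
As $A$ is simple and nuclear, we get $Q'=(A\otimes J)\rtimes\IR$ for an invariant ideal $J\subseteq E$.

For $e\in J$ and $f\in C_c(\IR)$, property (b) gives
\[
(\rho(e)\otimes1)\tilde U(f)=\hat\Psi((1\otimes e)\lambda(f))=0 .
\]
So $\rho(J)=0$, and therefore $Q'\subseteq Q$.
We conclude that $Q=(A\otimes J)\rtimes\IR$, which is $\sigma$-invariant.
\end{proof}

Next we pass from ideals to norm estimates inside $A$.

\begin{lemma}\label{lem:columns}
Let $\alpha$ be a flow on a unital, nuclear \cstar-algebra $A$, and let $t\in\IR$.
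Suppose that $\sigma_t$ fixes every ideal of $(A\otimes E)\rtimes\IR$, for every flow on a separable \cstar-algebra $E$.
Then there is a sequence of columns $x^{(n)}$ over $A$ with $|x^{(n)}|^2=1$ such that
\[
\|ax^{(n)}-x^{(n)}\alpha_t(a)\|\to0\qquad\text{and}\qquad\max_{|s|\leq1}\|\alpha_s(x^{(n)})-x^{(n)}\|\to0
\]
for all $a\in A$.
\end{lemma}
\begin{proof}
Fix a finite set $\CF\subset A$ and $R>0$.
For a column $x$ with $\|x\|\leq1$, put $m(x)=\frac1R\int_0^R\alpha_s(x)\,ds$ and
\[
\Delta(x)=\big(1-|x|^2\big)+|x-m(x)|^2+\sum_{a\in\CF}|ax-x\alpha_t(a)|^2\ \in A_+ .
\]
We have $\|\alpha_s(m(x))-m(x)\|\leq2/R$ for $|s|\leq1$.
So it suffices to show that $c=\inf_x\|\Delta(x)\|$ is zero, since we can then normalize $x$.
Suppose that $c>0$.

\textbf{Step 1: Reduction to a von Neumann algebra.}
The set of all $\Delta(x)$ is convex, as one sees by concatenating columns.
It is disjoint from the open convex set of self-adjoint elements with spectrum in $(-\infty,c)$.
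By the Hahn--Banach theorem, there is a state $\omega_0$ with $\omega_0(\Delta(x))\geq c$ for all $x$.
As $r\to0$, we have $\|\Delta(\alpha_r(x))-\alpha_r(\Delta(x))\|\to0$ uniformly in $x$.
So for small $\delta>0$, the state $\omega_1=\frac1\delta\int_0^\delta\omega_0\circ\alpha_r\,dr$ satisfies $\omega_1(\Delta(x))\geq c/2$ for all $x$.

This state is a vector state in the regular covariant representation induced from the GNS representation of $\omega_0$.
Let $N$ be the weak closure of $A$ in this representation.
It has separable predual, and $\alpha$ extends continuously to it.
Let $\omega$ be the average of $\omega_1$ and a faithful normal state on $N$.
By Kaplansky's density theorem,
\begin{equation}\label{eq:lower}
\omega(\Delta(x))\geq c/4\qquad\text{for every column $x$ over $N$ with }\|x\|\leq1 .
\end{equation}
Represent $N$ in standard form on $\CH$.
Let $U$ be the canonical implementation of $\alpha$, and let $\xi$ be the vector in the positive cone that represents $\omega$.
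It is cyclic and separating.

\textbf{Step 2: Approximating a twisted state.}
Let $E\subseteq N'$ be the \cstar-algebra of elements that are norm-continuous under $\ad(U)$.
It is weakly dense in $N'$.
We obtain a representation $\Pi$ of $\CA=(A\otimes E)\rtimes\IR$ on $\CH$.
Although $E$ need not be separable, each element of $\CA$ lies in the crossed product belonging to a separable invariant subalgebra of $E$.
So the hypothesis shows that $\Pi$ and $\Pi\circ\sigma_t$ have the same kernel.
Hence there is a net of unit vectors $\eta\in\CH^n$, with varying $n$, such that
\begin{equation}\label{eq:states}
\langle\eta,\Pi(Y)\eta\rangle\to\langle\xi,\Pi(\sigma_t(Y))\xi\rangle
\end{equation}
for all $Y\in\CA$.
As these functionals are states, \eqref{eq:states} also holds for multipliers $Y$.

For a vector $\zeta$, let $\phi_\zeta$ be its vector functional on $N'$.
We can arrange that $\|\phi_\eta-\phi_\xi\|\to0$.
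Indeed, let $\varepsilon>0$, and choose a probability density $k\in C_c(\IR)$ with $\|U(k)\xi-\xi\|<\varepsilon$.
For every $y\in N'$ we have
\[
U(k)^*yU(k)=\int\Big(\int k(r)k(r+s)\,U_r^*yU_r\,dr\Big)U_s\,ds ,
\]
and the inner integral defines an element of $C_c(\IR,E)$.
So this operator is the image under $\Pi$ of an element of $\CA$ that is fixed by $\sigma_t$.
By \eqref{eq:states}, we have $\phi_{U(k)\eta}\to\phi_{U(k)\xi}$ weakly in the predual of $N'$.
Convex combinations of the states in \eqref{eq:states} are of the same form, so by Mazur's theorem we may assume convergence in norm.
Since $\|U(k)\eta-\eta\|<\varepsilon$ eventually, we get $\|\phi_\eta-\phi_\xi\|<5\varepsilon$ eventually.
As $\varepsilon$ was arbitrary, this proves the assertion.

Fix a separable, unital, invariant, weakly dense \cstar-subalgebra $E_0\subseteq E$.
Choose a sequence $(\eta_n)$ such that $\|\phi_{\eta_n}-\phi_\xi\|\to0$ and such that \eqref{eq:states} holds on $(A\otimes E_0)\rtimes\IR$, and hence on its multipliers.
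Let $\zeta_n$ be the vector in the positive cone with $\phi_{\zeta_n}=\phi_{\eta_n}$.
The map $y\zeta_n\mapsto y\eta_n$, for $y\in N'$, defines a column $x_n$ over $N$ with $\|x_n\|\leq1$ and $x_n\zeta_n=\eta_n$.
The Araki--Powers--St{\o}rmer inequality gives $\|\zeta_n-\xi\|^2\leq\|\phi_{\eta_n}-\phi_\xi\|\to0$.
So we may replace $\eta_n$ by $x_n\xi$ in \eqref{eq:states}.

\textbf{Step 3: The contradiction.}
Since $\|x_n\xi\|\to1$, we have $\omega(1-|x_n|^2)\to0$.
Let $a\in\CF$ and $\varepsilon>0$.
Choose $y\in E_0$ with $\|(\alpha_t(a)-y)\xi\|<\varepsilon$.
By \eqref{eq:states}, we have $\|(a-y)x_n\xi\|<\varepsilon$ for large $n$.
Also $\|yx_n\xi-x_n\alpha_t(a)\xi\|<\varepsilon$, because $y$ commutes with $x_n$.
Hence $\|(ax_n-x_n\alpha_t(a))\xi\|\to0$.

Similarly, let $s\in\IR$, and choose $y\in E_0$ with $\|y\xi-U_s^*\xi\|<\varepsilon$.
Then $\alpha_s(x_n)\xi=U_sx_nU_s^*\xi$ is within $\varepsilon$ of $U_syx_n\xi$.
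By \eqref{eq:states}, we have $\|(U_sy-1)x_n\xi\|<\varepsilon$ for large $n$.
Hence $\|(\alpha_s(x_n)-x_n)\xi\|\to0$ for every $s$.
By dominated convergence, $\|(m(x_n)-x_n)\xi\|\to0$.
Altogether $\omega(\Delta(x_n))\to0$, which contradicts \eqref{eq:lower}.
\end{proof}

\begin{rem}\label{rem:corner}
Every flow on a Kirchberg algebra is stably cocycle conjugate to a flow on a unital Kirchberg algebra.
To see this, choose a non-zero projection in the domain of the generator.
After perturbing the generator by a bounded inner derivation, this projection is invariant.
Now restrict the flow to the corresponding full corner.
\end{rem}

\begin{theorem}\label{thm:dual}
Let $\alpha$ be a flow on a separable, simple, nuclear \cstar-algebra $A$.
Then $\hat\alpha\otimes\id_{\CO_\infty}$ has the Rokhlin property if and only if $\alpha$ is unobstructed.
\end{theorem}
\begin{proof}
If $\alpha$ is obstructed, then some $\hat\alpha_q$ with $q\neq0$ is inner by Lemma~\ref{lem:obstruction}(ii).
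This rules out the Rokhlin property.

Suppose that $\alpha$ is unobstructed.
Neither the hypothesis nor the conclusion changes if we tensor $\alpha$ with $\id_{\CO_\infty}$ or pass to a stably cocycle conjugate flow.
So by Remark~\ref{rem:corner}, we may assume that $A$ is unital.

Put $B=(A\rtimes_\alpha\IR)\otimes\CO_\infty$ and identify $\CO_\infty$ with $\CO_\infty^{\otimes\infty}$.
Let $r_1^{(n)},r_2^{(n)},\dots$ be the generating isometries of the $n$-th tensor factor.
Fix $t\in\IR$.
By Proposition~\ref{prop:ideals}, there are columns $x^{(n)}$ as in Lemma~\ref{lem:columns}.
Then
\[
y_n=\sum_ix_i^{(n)}\lambda_t\otimes r_i^{(n)}\in\CM(B)
\]
is an isometry, and $(\hat\alpha_p\otimes\id)(y_n)=e^{ipt}y_n$ for all $p$.
For $a\in A$ and $s\in\IR$ we have
\[
\|[a,y_n]\|=\|ax^{(n)}-x^{(n)}\alpha_t(a)\|,\qquad\|[\lambda_s,y_n]\|=\|\alpha_s(x^{(n)})-x^{(n)}\| .
\]
Both tend to zero, the second uniformly on compact sets.
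The sequence $(y_n)$ also asymptotically commutes with $1\otimes\CO_\infty$.
So it defines an isometry of frequency $t$ in the central sequence algebra of $B$.
Lemma~\ref{lem:isometries} finishes the proof.
\end{proof}

\begin{cor}\label{cor:rokhlin}
Let $\beta$ be a flow on a separable, nuclear \cstar-algebra $B$ without non-trivial invariant ideals.
Then $\beta\otimes\id_{\CO_\infty}$ has the Rokhlin property if and only if $\beta$ is pointwise outer and $B\rtimes_\beta\IR$ is simple.
\end{cor}
\begin{proof}
The two conditions are necessary by Remark~\ref{rem:rokhlin}.
Conversely, suppose that they hold, and consider $\alpha=\hat\beta$ on the simple, nuclear \cstar-algebra $B\rtimes_\beta\IR$.
By Takai duality, $\hat\alpha$ is stably cocycle conjugate to $\beta$, and is thus pointwise outer.
By Lemma~\ref{lem:obstruction}(ii), $\alpha$ is unobstructed.
Now apply Theorem~\ref{thm:dual}.
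\end{proof}

\section{Classification and some applications}

We can now prove Theorem~\ref{A}.

\begin{theorem}\label{thm:classification}
Let $\alpha$ and $\beta$ be unobstructed flows on separable, simple, nuclear \cstar-algebras $A$ and $B$.
Let $\CD$ be $\CO_2$ or $\CO_\infty$.
The following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $\alpha\otimes\id_{\CD\otimes\CK}\cc\beta\otimes\id_{\CD\otimes\CK}$;
\item there is an isomorphism $(A\rtimes_\alpha\IR)\otimes\CD\otimes\CK\to(B\rtimes_\beta\IR)\otimes\CD\otimes\CK$ whose induced homeomorphism of primitive ideal spaces intertwines the dual flows;
\item there is a homeomorphism $h:\prim(A\rtimes_\alpha\IR)\to\prim(B\rtimes_\beta\IR)$ that intertwines the dual flows and, if $\CD=\CO_\infty$, over which $A\rtimes_\alpha\IR$ and $B\rtimes_\beta\IR$ are equivalent in ideal-related $KK$-theory.
\end{enumerate}
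\end{theorem}
\begin{proof}
A cocycle conjugacy induces an isomorphism of crossed products that intertwines the dual flows.
So (i) implies (ii).
Tensoring with $\CD\otimes\CK$ does not change the primitive ideal space, and for $\CD=\CO_\infty$ it does not change the ideal-related $KK$-class.
So (ii) and (iii) are equivalent by Theorem~\ref{thm:kirchberg}.

Assume (ii).
Since $\CD\cong\CD\otimes\CO_\infty$, Theorem~\ref{thm:dual} shows that $\hat\alpha\otimes\id_{\CD\otimes\CK}$ and $\hat\beta\otimes\id_{\CD\otimes\CK}$ have the Rokhlin property.
Using the isomorphism in (ii), we view them as flows on one separable, nuclear, $\CO_\infty$-absorbing \cstar-algebra.
They induce the same flow on its primitive ideal space, so they are cocycle conjugate by Theorem~\ref{thm:szabo}.
Their dual flows are then conjugate.
By Takai duality, these dual flows are cocycle conjugate to $\alpha\otimes\id_{\CD\otimes\CK}$ and $\beta\otimes\id_{\CD\otimes\CK}$, respectively.
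This gives (i).
\end{proof}

Every flow $\alpha$ on a stable \cstar-algebra satisfies $\alpha\cc\alpha\otimes\id_\CK$; see \cite[Proposition 1.4]{GS}.
So for equivariantly $\CD$-stable flows on stable Kirchberg algebras, condition (i) simply says that $\alpha\cc\beta$.
For $\CO_2$ there is also a unital version.

\begin{cor}\label{cor:O2}
Two unobstructed, equivariantly $\CO_2$-stable flows on $\CO_2$ are cocycle conjugate if and only if the dual flows on the primitive ideal spaces of their crossed products are conjugate.
\end{cor}
\begin{proof}
Only the ``if'' part needs an argument.
By Theorem~\ref{thm:classification}, the flows $\alpha\otimes\id_\CK$ and $\beta\otimes\id_\CK$ are cocycle conjugate.
Any two non-zero projections in $\CO_2\otimes\CK$ are unitarily equivalent in the multiplier algebra.
So we may assume that the isomorphism fixes $1\otimes e_{11}$.
This projection is invariant under both flows, and therefore commutes with the cocycle.
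Cutting down by it gives $\alpha\cc\beta$.
\end{proof}

\begin{cor}\label{cor:range}
Let $\rho$ be a minimal flow on a second-countable, locally compact Hausdorff space $X$.
Then there is an unobstructed, equivariantly $\CO_2$-stable flow $\alpha$ on $\CO_2$ such that the dual flow on $\prim(\CO_2\rtimes_\alpha\IR)$ is conjugate to $\rho$.
It is unique up to cocycle conjugacy.
\end{cor}
\begin{proof}
Let $\gamma$ be a Rokhlin flow on $\CO_2$; see \cite[Example 6.8]{Sz19}.
The flow $\beta=\rho\otimes\gamma\otimes\id_{\CO_2}$ on $C_0(X)\otimes\CO_2\otimes\CO_2$ has the Rokhlin property and no non-trivial invariant ideals.
So its crossed product is a simple, nuclear, $\CO_2$-absorbing \cstar-algebra.
The flow $\hat\beta$ is equivariantly $\CO_2$-stable, and its dual flow is stably cocycle conjugate to $\beta$.
Thus $\hat\beta$ is unobstructed by Theorem~\ref{thm:dual}, and its invariant is $\rho$.

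By Remark~\ref{rem:corner}, $\hat\beta$ is stably cocycle conjugate to a flow $\alpha_0$ on a unital Kirchberg algebra.
Then $\alpha=\alpha_0\otimes\id_{\CO_2}$ is as required.
Uniqueness is Corollary~\ref{cor:O2}.
\end{proof}

In particular, the cocycle conjugacy problem for flows on $\CO_2$ contains the conjugacy problem for minimal flows on compact metrizable spaces.

\section{Multi-flows with the Rokhlin property along every line}

In this section we answer \cite[Question 6.12]{Sz19}.
The example comes from a topological system in which no direction can be told apart from the others by minimality.

\begin{lemma}\label{lem:horo}
There is a free action $\rho$ of $\IR^2$ on a compact manifold $X$ such that every line in $\IR^2$ acts minimally.
\end{lemma}
\begin{proof}
Put $G=\mathrm{PSL}_2(\IC)$.
Choose a torsion-free cocompact lattice $\Gamma\subset G$ whose hyperbolic $3$-manifold contains no closed immersed totally geodesic surface; see \cite[Section 5.3]{MR}.
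Let $\IR^2\cong\IC$ act on $X=\Gamma\backslash G$ through the upper triangular unipotent matrices.
A cocompact lattice contains no non-trivial unipotent elements, so this action is free.

By Ratner's theorem \cite{Ra}, the closure of an orbit of a line is an orbit of a closed connected subgroup $H$.
This subgroup contains the line and meets a conjugate of $\Gamma$ in a lattice.
It cannot be solvable: a loxodromic element of $H$ would dilate the unipotent radical of $H$, contradicting unimodularity, so the lattice would be trivial although $H$ is not compact.
It cannot be conjugate to $\mathrm{PSL}_2(\IR)$, by the choice of $\Gamma$.
Hence $H=G$.
\end{proof}

We use below that a crossed product by a second-countable abelian group is simple if the action on the primitive ideal space is free and minimal \cite{GR}.

\begin{theorem}\label{thm:multiflow}
For every $k\geq2$ there is an equivariantly $\CO_2$-stable action $\alpha:\IR^k\curvearrowright\CO_2\otimes\CK$ with the following properties:
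\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item for every non-zero $w\in\IR^k$, the flow $t\mapsto\alpha_{tw}$ has the Rokhlin property;
\item the crossed product by $\alpha$ is isomorphic to $\CO_2\otimes\CK$;
\item $\alpha$ does not have the Rokhlin property.
\end{enumerate}
\end{theorem}
\begin{proof}
First let $k=2$.
Let $\rho:\IR^2\curvearrowright X$ be as in Lemma~\ref{lem:horo}, and put $A=C(X)\rtimes_\rho\IR^2$.
This algebra is simple and nuclear.
Let $W$ be the projective representation of $\IR^2$ on $L^2(\IR)$ given by $(W_{(s,t)}\xi)(r)=e^{itr}\xi(r-s)$.
We define
\[
\alpha=\hat\rho\otimes\ad(W)\otimes\id_{\CO_2\otimes\CK}\quad\text{on}\quad A\otimes\CK(L^2(\IR))\otimes\CO_2\otimes\CK\cong\CO_2\otimes\CK .
\]

(i): For a closed subgroup $H\subseteq\IR^2$, Green's theorem shows that $A\rtimes_{\hat\rho}H$ is Morita equivalent to $C(X)\rtimes_\rho H^\perp$.
If $H$ is contained in a line, then $H^\perp$ contains a line, so it acts freely and minimally.
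Hence $A\rtimes_{\hat\rho}H$ is simple.
Applying this to $H=\IR w$ and $H=T\IZ w$, we see that the flow $t\mapsto\hat\rho_{tw}$ has a simple crossed product and is pointwise outer.
The same is true for a Rokhlin flow on $\CO_2$.
By Theorem~\ref{thm:classification}, these two flows become cocycle conjugate after tensoring with $\id_{\CO_2\otimes\CK}$.
Now (i) follows from Remark~\ref{rem:rokhlin}.

(ii): Exchanging the order of the two crossed products gives
\[
\big(A\otimes\CK(L^2(\IR))\big)\rtimes_{\hat\rho\otimes\ad(W)}\IR^2\cong\Big(C(X)\otimes\big(\CK(L^2(\IR))\rtimes_{\ad(W)}\IR^2\big)\Big)\rtimes\IR^2 .
\]
Here the last copy of $\IR^2$ acts by $\rho$ on $C(X)$, and by the dual action, up to a sign, on the second tensor factor.
By the Stone--von Neumann theorem, this second tensor factor is isomorphic to $\CK$.
The induced action on the primitive ideal space is thus $\rho$, which is free and minimal.
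So the crossed product is simple and nuclear, and it becomes $\CO_2\otimes\CK$ after tensoring with $\CO_2\otimes\CK$.

(iii): Suppose that $\alpha$ has the Rokhlin property.
Then so does $\alpha\otimes\ad(\overline W)$.
Since $W\otimes\overline W$ is a genuine unitary representation, this action is cocycle conjugate to $\hat\rho\otimes\id_{\CO_2\otimes\CK}$.
By Takai duality, its crossed product is isomorphic to $C(X)\otimes\CO_2\otimes\CK$, which is not simple.
This contradicts Remark~\ref{rem:rokhlin}.

For $k>2$, let $\gamma$ be a Rokhlin action of $\IR^{k-2}$ on $\CO_2$; see \cite[Example 6.8]{Sz19}.
Let $(w_1,w_2)\in\IR^2\times\IR^{k-2}$ act by $\alpha_{w_1}\otimes\gamma_{w_2}$.
Along every line, at least one of the two tensor factors is a Rokhlin flow, which gives (i).
The crossed product is the tensor product of the two simple crossed products, which gives (ii).
The restriction to $\IR^2$ is $\alpha\otimes\id_{\CO_2}\cc\alpha$, which gives (iii).
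\end{proof}

The action in Theorem~\ref{thm:multiflow} is pointwise outer, and the primitive ideal space of its crossed product is a point.
The same holds for a Rokhlin action of $\IR^k$ on $\CO_2\otimes\CK$.
So for $k\geq2$, the invariant of Theorem~\ref{thm:classification} is not complete.

For flows, the main remaining problem is whether the stabilization in Theorem~\ref{thm:classification} can be detected in the crossed product.
By Corollary~\ref{cor:rokhlin}, a positive answer to the following question would show that every pointwise outer flow on a Kirchberg algebra with purely infinite simple crossed product has the Rokhlin property.

\begin{question}\label{q}
Let $\alpha$ be a flow on a Kirchberg algebra $A$ such that $A\rtimes_\alpha\IR$ absorbs $\CO_\infty$.
Is $\alpha$ equivariantly $\CO_\infty$-stable?
\end{question}

\end{document}
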